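# Quantitative stability of monopoles of arbitrary charge in the SU(2) Yang–Mills–Higgs model: Rigidity and the Energy Gap

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider an SU(2) Yang–Mills–Higgs field on $\mathbb R^3$ in the Prasad–Sommerfield limit, with charge $k\ge1$ and with energy exceeding the Bogomolny bound by $\delta^2$. If $\delta^2\le\varepsilon/k$, we find a monopole at distance at most $Ck\delta$. The distance combines the covariant Dirichlet norm with the $L^2$ norm on the region where the Higgs field is small. The constants are universal, and the factor $k$ is optimal for this distance. We also determine the order of the energy gap above the monopoles. Every other solution of the field equations has $\delta^2>\varepsilon/k$, and there are such solutions of arbitrarily large charge with $\delta^2\le C/k$. Thus monopoles, unlike instantons, have no energy gap that is uniform in the charge.

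## 1. Introduction

### 1.1. The model

Identify $\mathfrak g=\mathfrak{su}(2)$ with Euclidean $\mathbb R^3$, the bracket being the cross product. A configuration $c=(A,\Phi)$ consists of a connection $A=(A_1,A_2,A_3)$ and a Higgs field $\Phi$, all $\mathfrak g$-valued on $\mathbb R^3$. Put
$$D_j=\partial_j+[A_j,\cdot\,],\qquad B_l=\sum_{i,j}\epsilon_{lij}\Big(\partial_iA_j+\tfrac12[A_i,A_j]\Big),\qquad F=(B,D\Phi).$$
The energy and the configuration space are
$$E(c)=\int_{\mathbb R^3}\big(|B|^2+|D\Phi|^2\big)\,dx,\qquad \mathcal C=\{c\in H^1_{\rm loc}:\ E(c)<\infty,\ 1-|\Phi|\in L^6\}.$$
Critical points of $E$ solve
$$\sum_jD_jD_j\Phi=0,\qquad \operatorname{curl}_AB=[D\Phi,\Phi].\tag{1.1}$$
Weak solutions in $\mathcal C$ are smooth in a suitable gauge [JT]. The charge
$$k=\frac1{4\pi}\int\langle B,D\Phi\rangle\,dx$$
is an integer [JT, Gr]. We write $\mathcal C_k$ for the configurations of charge $k$. Replacing $\Phi$ by $-\Phi$ reverses its sign.

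### 1.2. Static solutions

Completing the square [Bog] gives
$$E(c)=8\pi k+\delta(c)^2,\qquad \delta(c)=\|\mathfrak b\|_2,\qquad \mathfrak b=\mathfrak b(c)=B-D\Phi .\tag{1.2}$$
A configuration with $\mathfrak b=0$ is a *monopole*. Let $\mathcal M_k\subset\mathcal C_k$ be the set of monopoles, in all gauges. It is nonempty for every $k\ge1$ [JT]. The charge-one monopole of Prasad and Sommerfield [PS] has $|\Phi|=\coth r-1/r$. We call a solution of (1.1) of nonnegative charge *non-minimal* if $\delta>0$.

### 1.3. Perturbations of a configuration

Set $\nabla_j=D_j$ for $j\le3$, $\nabla_4=[\Phi,\cdot\,]$, and $\nabla=(\nabla_1,\dots,\nabla_4)$. The energy space at $c$ is
$$H_c=\{\xi\in L^6\cap H^1_{\rm loc}:\ \nabla\xi\in L^2\}.$$
Let $\mathbf e_1,\mathbf e_2,\mathbf e_3$ be the imaginary units of the quaternions $\mathbb H$. We identify a perturbation $\psi=(a,\phi)$ with the $\mathbb H\otimes\mathfrak g$-valued function $\sum a_j\mathbf e_j-\phi$, and $\mathfrak b$ with $\sum\mathfrak b_j\mathbf e_j$. Let
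$$\mathcal D=\sum_j\mathbf e_j\nabla_j+\nabla_4,\qquad \mathcal D^*=\sum_j\mathbf e_j\nabla_j-\nabla_4 ,$$
with the $\mathbf e_j$ acting on the left. Then
$$\mathfrak b(c+\psi)=\mathfrak b+\operatorname{Im}\mathcal D\psi+Q(\psi,\psi),\tag{1.3}$$
where $Q$ is the symmetric bilinear map with
$$Q(\psi,\psi)_l=\tfrac12\sum_{i,j}\epsilon_{lij}[a_i,a_j]-[a_l,\phi].$$
The equation $\operatorname{Re}\mathcal D\psi=0$ is the background gauge condition.

The mass term $\nabla_4\psi$ degenerates on the *core* $\{|\Phi|\le\frac12\}$. We therefore measure perturbations by
$$\|\psi\|_c^2=\int_{\mathbb R^3}|\nabla\psi|^2\,dx+\int_{\{|\Phi|\le1/2\}}|\psi|^2\,dx .\tag{1.4}$$

### 1.4. Results: Rigidity and the energy gap near the monopoles

In both theorems, $\varepsilon>0$ and $C$ are universal constants.

**Theorem 1.1 (Quantitative stability).** *Let $k\ge1$.*

*(i) If $c\in\mathcal C_k$ and $\delta(c)^2\le\varepsilon/k$, then there is $\psi\in H_c$ with*
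$$c+\psi\in\mathcal M_k,\qquad \|\psi\|_c\le Ck\,\delta(c).$$
*Under the same hypothesis,*
$$\delta(c)\le Ck\,\sup\{dE_c(\psi):\ \psi\in H_c,\ \|\psi\|_c\le1\}.\tag{1.5}$$

*(ii) For every $c\in\mathcal C_k$ there is $c'\in\mathcal M_k$ with $\|F(c)-F(c')\|_2\le Ck\,\delta(c)$.*

*(iii) If $k\ge C$, there are $c\in\mathcal C_k$ with arbitrarily small $\delta(c)>0$ such that $\|c'-c\|_c\ge k\,\delta(c)/C$ for all $c'\in\mathcal M_k$.*

The second theorem shows that the range $\delta^2\le\varepsilon/k$ of the gradient inequality (1.5) has the correct order.

**Theorem 1.2 (The energy gap).**

*(i) Every non-minimal solution of charge $k\ge1$ has $E>8\pi k+\varepsilon/k$.*

*(ii) For every $k\ge C$ there is a smooth solution of (1.1), of some charge $k'\in[k/C,k]$, with*
$$8\pi k'<E\le8\pi k'+C/k .$$

**Remark 1.3.** The lower bound in Theorem 1.1(iii) comes from the second term of (1.4). We do not determine the best dependence on $k$ for the first term alone, or in part (ii). Theorem 1.2(ii) locates the charge $k'$ only up to a fixed factor.

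### 1.5. Previous results

*Monopoles.* The moduli spaces are described in [Do, AH]. The variational theory of $E$ is due to Taubes. He found a non-minimal solution of charge zero from a loop of monopole–antimonopole pairs [T1], and he proved that non-minimal solutions are unstable [T2].

The closest earlier work is [T3]. There Taubes constructs solutions of arbitrarily large energy in every charge. He also shows that, for each fixed $k$, a sufficiently low sublevel set of $E$ deforms onto the monopoles and contains no other critical point. For fixed $k$ and with unspecified constants, Theorem 1.1(i) is close to that analysis. To our knowledge, the dependence on $k$, its optimality, and the existence of non-minimal solutions arbitrarily close to the Bogomolny bound are new.

*Other self-dual theories.* For planar vortices there are no non-minimal solutions [JT], and Halavati [Ha] proved quantitative stability with a constant depending on the degree. For maps between two-spheres see [BMS, To] in degree one, and [Ru] in higher degree, where a logarithm is lost. For Yang–Mills connections on $S^4$, the gap above the instantons is bounded below independently of the charge; see [GKS] and the references there.

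*Methods.* Several of our tools have earlier sources.

- The factorization of the linearized operator is classical [Wb, JT].
- Correcting an approximate solution by $\mathcal D^*\omega$, and measuring errors by the supremum of their Newtonian potential, are techniques of Taubes [JT, T4]; see also [Fe].
- Monopoles with a core of radius comparable to $k$ are Bolognesi's magnetic bags [Bol]. Shells of unit monopoles appear in [LW] and, rigorously, in [T5]. Nested shells were considered by Manton [Ma].
- The use of characteristic classes of a Dirac index to force extra zero modes goes back to Atiyah and Jones [AJ]. The index bundle of monopoles is studied in [CJ, MS].

### 1.6. Notation

Constants in $\lesssim$, $\asymp$ and $O(\cdot)$ are universal, and $\kappa$ denotes small positive universal constants. We write
$$u=|\Phi|,\qquad \Omega=\{u<3/4\},\qquad G(x)=\frac1{4\pi|x|},$$
$$\|f\|_{\rm ul}=\sup_x\|f\|_{L^2(B_1(x))},\qquad \|f\|_\sharp=\|G*|f|\|_\infty .$$
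Where $u>0$, the component of $\xi$ orthogonal to $\Phi$ is $\xi^\perp$. It satisfies $|\nabla_4\xi|=u|\xi^\perp|$.

## 2. Overview

### 2.1. The stability estimate

Up to a term linear in $\mathfrak b$, the super-symmetric partner $\mathcal D\mathcal D^*$ is the diagonal operator $L=-\sum\nabla_\mu^2$, to which Kato's inequality applies. However, $L$ has no spectral gap, because fields parallel to $\Phi$ are massless. So $L$ cannot be inverted on a general error in $L^2$.

We first remove the massless part of the error by solving a constant-coefficient equation. A Hardy inequality makes the cost of this step independent of $k$. The main remaining error is supported in $\Omega$, which has volume $O(k^3)$, and its Newtonian potential is $O(\sqrt k\,\delta)$. This is the origin of the condition $\delta^2\le\varepsilon/k$. Sections 3 and 4 carry this out.

### 2.2. The non-minimal solutions

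The energy of an antimonopole is proportional to the local size of the Higgs field. In Section 5 we place $k+1$ monopoles on nested spheres, so that the Higgs field has size $1/k$ on a ball of radius comparable to $k$. An antimonopole at the center then costs $O(1/k)$.

Varying the phases of the monopoles gives a $(k+1)$-torus of configurations of charge $k$. In Section 6 we show that its Dirac index has a nonzero Stiefel–Whitney class in degree $k+1$. Where $k\delta^2$ is small, that index is a vector bundle of rank $k$. Hence the gradient flow cannot push the whole torus into that region, and this produces a critical point.

## 3. Domains and super-symmetry

### 3.1. The energy space

**Lemma 3.1.** *Let $c\in\mathcal C$. Then $|\Omega|\lesssim E^3$. The space $H_c$ is a Hilbert space with norm $\|\nabla\xi\|_2\gtrsim\|\xi\|_6$, and compactly supported elements are dense. For $\mathfrak g$-valued $\xi,\xi'\in H_c$,*
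$$\begin{aligned}\|[\xi,\xi']\|_{L^2(u\ge1/2)}&\lesssim\|\nabla\xi\|_2\|\nabla\xi'\|_2,\\ \|[\xi,\xi']\|_{2}&\lesssim(1+E)^{1/2}\|\nabla\xi\|_2\|\nabla\xi'\|_2 .\end{aligned}\tag{3.1}$$
*If $\psi\in H_c$, then $c+\psi\in\mathcal C$ has the same charge as $c$, and $H_{c+\psi}=H_c$ with equivalent norms. On $c+H_c$ the energy is a continuous polynomial, and*
$$dE_c(\psi)=2\langle\mathfrak b,\mathcal D\psi\rangle .\tag{3.2}$$

*Proof.* The inequalities of Kato and Sobolev give $\|1-u\|_6^2\lesssim E$ and $\|\xi\|_6\lesssim\|\nabla\xi\|_2$. These imply the volume bound and completeness. For a cutoff $\zeta_R$ at scale $R$ we have $\|\xi\,\partial\zeta_R\|_2\lesssim\|\xi\|_{L^6(|x|>R)}$, which gives density.

On $\{u\ge\frac12\}$ the norms of $\xi^\perp$ in $L^2$ and $L^6$, hence in $L^3$, are $O(\|\nabla\xi\|_2)$. Since
$$|[\xi,\xi']|\le|\xi^\perp||\xi'|+|\xi||\xi'^\perp|,$$
the first estimate in (3.1) follows. On $\Omega$ we use the bound $|\Omega|^{1/6}\|\xi\|_6\|\xi'\|_6$.

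By (3.1), the map $\psi\mapsto F(c+\psi)\in L^2$ is a continuous polynomial, and $H_c\subset H_{c+\psi}$ continuously. Exchanging $c$ and $c+\psi$ gives equality. The Bianchi identity gives
$$\langle B,D\Phi\rangle=\operatorname{div}\langle B,\Phi\rangle\tag{3.3}$$
in distributions. So compactly supported perturbations preserve the charge, and by density all $\psi\in H_c$ do. Now (3.2) follows from (1.2) and (1.3). ∎

For the rest of this section and in Section 4, we assume only that $k\ge1$ and that $c\in\mathcal C$ satisfies
$$\delta=\delta(c)\le1,\qquad E(c)\le8\pi k+1 .\tag{3.4}$$

**Lemma 3.2.** *If $\chi\in L^6\cap L^\infty$ is real and $\partial\chi\in L^2\cap L^3$, then*
$$\|\chi F\|_2\lesssim\|\partial\chi\|_2+\delta\big(\|\chi\|_\infty+\|\partial\chi\|_3\big).$$
*In particular $\|F\|_{\rm ul}\lesssim1$.*

*Proof.* Let $p=(u-1)_+$. Replacing $\Phi$ by $\Phi/\max(1,u)$ is a perturbation in $H_c$, and it lowers the energy by at least $\|\partial p\|_2^2$. It preserves the charge, so $\|\partial p\|_2\le\delta$ by (1.2). Hence $\|p\|_6\lesssim\delta$.

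For compactly supported $\chi$, identity (3.3) gives
$$\int\chi^2|F|^2=\int\chi^2|\mathfrak b|^2-4\int\chi\,\partial\chi\cdot\langle B,\Phi\rangle .$$
Therefore $\|\chi F\|_2\lesssim\delta\|\chi\|_\infty+\|u\,\partial\chi\|_2$. We conclude from $u\le1+p$ and Hölder's inequality. The general case follows by cutting off. ∎

### 3.2. The super-symmetric partner

For a $\mathfrak g$-valued vector field $V$, write $V\cdot\omega=\sum\mathbf e_j[V_j,\omega]$. The quaternion relations give
$$\mathcal D\mathcal D^*=L+\mathfrak b\,\cdot\ ,\qquad \mathcal D^*\mathcal D=L+(B+D\Phi)\,\cdot\ ,\qquad L=-\sum_{\mu=1}^4\nabla_\mu^2 .\tag{3.5}$$
By approximation, these identities hold as quadratic forms on compactly supported $H^1$ functions.

Apply the second identity to a cutoff of $\psi\in H^1_{\rm loc}$. The curvature term is absorbed using $\|F\|_{\rm ul}\lesssim1$ and $\|\xi\|_4^2\lesssim\|\xi\|_2^{1/2}\|\nabla\xi\|_2^{3/2}$. This yields
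$$\|\nabla\psi\|_{L^2(B_1(x))}\lesssim\|\mathcal D\psi\|_{L^2(B_2(x))}+\|\psi\|_{L^2(B_2(x))}.\tag{3.6}$$

For $f\in L^2$ put
$$\|f\|_*=\sup\{\langle f,\xi\rangle:\ \xi\in H_c\cap L^2,\ \|\nabla\xi\|_2\le1\}.$$
Kato's inequality gives
$$\|f\|_*\lesssim\|f\|_{6/5},\qquad \|f\|_*^2\le\langle|f|,G*|f|\rangle\le\|f\|_1\|f\|_\sharp .\tag{3.7}$$
Let $Y=\{f\in L^2:\|f\|_*<\infty\}$, and define
$$\|f\|_{\rm I}=\|f\|_2+\|f\|_*,\qquad \|f\|_{\rm II}=\|f\|_\sharp+\|f\|_{\rm ul}+k^{-1/2}\|f\|_{\rm I},$$
$$\|f\|_Y=\inf\{\|f_1\|_{\rm I}+\|f_2\|_{\rm II}:\ f=f_1+f_2\}.$$
Since $\|f\|_Y\le\|f\|_{\rm I}\le\sqrt k\,\|f\|_Y$, the space $Y$ is complete. For $f\in Y$, the Riesz theorem gives a unique $\omega=L^{-1}f\in H_c$, and $\|\nabla\omega\|_2=\|f\|_*$.

**Lemma 3.3.** *Let $f\in Y$, $\omega=L^{-1}f$ and $\psi=\mathcal D^*\omega$. Then $\psi\in H_c$ and*
$$\|\omega\|_\infty+\|\psi\|_2+\|\nabla\psi\|_2\lesssim\|f\|_{\rm I},\tag{3.8}$$
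$$\|\omega\|_\infty+\big\||\psi|^2\big\|_\sharp^{1/2}+\|\psi\|_{\rm ul}+\|\nabla\psi\|_{\rm ul}\lesssim\|f\|_Y .\tag{3.9}$$

*Proof.* In distributions,
$$-\Delta|\omega|\le|f|,\qquad -\tfrac12\Delta|\omega|^2+|\nabla\omega|^2=\langle f,\omega\rangle .\tag{3.10}$$
The kernel of $(1-\Delta)^{-1}$ is positive and lies in $L^{6/5}\cap L^2$. Hence $\|\omega\|_\infty\lesssim\|f\|_2+\|\omega\|_6\lesssim\|f\|_{\rm I}$.

Since $c\in H^1_{\rm loc}$, the equation gives successively $\Delta\omega\in L^{3/2}_{\rm loc}$, $\partial\omega\in L^3_{\rm loc}$ and $\omega\in H^2_{\rm loc}$. Thus $\psi\in H^1_{\rm loc}$, with
$$|\psi|\le2|\nabla\omega|,\qquad \mathcal D\psi=f+\mathfrak b\cdot\omega .$$
Summing (3.6) over a lattice proves (3.8).

The left side of (3.9) is subadditive in $f$. It is $O(\|f\|_{\rm I})$ by (3.8), because $\||\psi|^2\|_\sharp\lesssim\|\psi\|_2^2+\|\psi\|_4^2$. It remains to bound it by $\|f\|_{\rm II}$.

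The function $(|\omega|-G*|f|)_+$ is subharmonic and lies in $L^6$, so it vanishes. Hence $\|\omega\|_\infty\le\|f\|_\sharp$. Next, by (3.10), the nonnegative function
$$w=G*(|f||\omega|)+\tfrac12\big(\|\omega\|_\infty^2-|\omega|^2\big)$$
satisfies $-\Delta w\ge|\nabla\omega|^2$. Therefore $G*|\nabla\omega|^2\le w\le\frac32\|f\|_\sharp^2$. This bounds the second and third terms of (3.9), and (3.6) bounds the last. ∎

**Lemma 3.4.**

*(a) If $f\in L^2$ vanishes outside $\Omega$, then $\|f\|_Y\lesssim\sqrt k\,\|f\|_2$.*

*(b) If $f\in L^2$ vanishes on $\{u<\frac12\}$ and is pointwise orthogonal to $\Phi$, then $\|f\|_{\rm I}\lesssim\|f\|_2$.*

*(c) If $\psi=\mathcal D^*L^{-1}f$, $\psi'=\mathcal D^*L^{-1}f'$ and $|g|\le|\psi||\psi'|$, then $\|g\|_{\rm II}\lesssim\|f\|_Y\|f'\|_Y$.*

*Proof.* (a) By rearrangement, $\int_\Omega G(x-y)^2dy\lesssim|\Omega|^{1/3}\lesssim k$. So $\|f\|_\sharp\lesssim\sqrt k\|f\|_2$. Also $\|f\|_*\lesssim|\Omega|^{1/3}\|f\|_2\lesssim k\|f\|_2$ by (3.7).

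(b) We have $|\langle f,\xi\rangle|\le2\|f\|_2\|\nabla_4\xi\|_2$.

(c) Normalize $\|f\|_Y=\|f'\|_Y=1$. Lemma 3.3 gives $\|g\|_\sharp\lesssim1$ and $\|g\|_1\lesssim k$, so $\|g\|_*\lesssim\sqrt k$ by (3.7). On each unit ball, the Sobolev inequality and (3.9) give
$$\|g\|_{L^2(B_1)}\le\|\psi\|_{L^4(B_1)}\|\psi'\|_{L^4(B_1)}\lesssim\|\psi'\|_{L^2(B_1)}+\|\nabla\psi'\|_{L^2(B_1)}.$$
Hence $\|g\|_{\rm ul}\lesssim1$ by (3.9), and $\|g\|_2\lesssim\sqrt k$ by (3.8). ∎

## 4. Correcting an approximate monopole

### 4.1. The massless component

Fix a smooth function $h$ with $0\le h\le1$, $h=0$ on $[0,\frac12]$ and $h=1$ on $[\frac34,\infty)$. Let $\mathbf n=h(u)\Phi/u$. Then $|D\mathbf n|\lesssim|D\Phi|$ and $\nabla_4\mathbf n=0$. Outside $\Omega$, the vector $\mathbf n$ has unit length and $D\mathbf n$ is orthogonal to $\Phi$.

**Lemma 4.1.** *There is an $\mathbb H$-valued function $\varphi$ such that $\psi_0=\varphi\,\mathbf n$ lies in $H_c$, and such that $\psi_0$ and $f_0=\mathfrak b+\mathcal D\psi_0$ satisfy*
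$$\|\psi_0\|_\infty+\|\nabla\psi_0\|_2\lesssim\delta,\qquad \|f_0\|_Y\lesssim\sqrt k\,\delta .$$

*Proof.* Let $\beta=\sum\langle\mathfrak b_j,\mathbf n\rangle\mathbf e_j$ and $y=(1-\Delta)^{-1}\beta$, so that $\|y\|_{H^2}\lesssim\delta$. The square of $\sum\mathbf e_j\partial_j$ is $-\Delta$. So there is $\varphi\in L^6$ with
$$\sum_j\mathbf e_j\partial_j\varphi=-y,\qquad \|\partial\varphi\|_{H^2}\lesssim\delta .$$
In particular $\|\varphi\|_\infty+\|\partial\varphi\|_3\lesssim\delta$. Lemma 3.2 gives $\|\varphi\,D\mathbf n\|_2\lesssim\delta$, which proves the bound on $\psi_0$.

We have
$$f_0=\Big(\mathfrak b-\beta\mathbf n+\sum_j\mathbf e_j\varphi\,D_j\mathbf n\Big)-(\Delta y)\,\mathbf n .$$
The bracket has $L^2$ norm $O(\delta)$ and is orthogonal to $\Phi$ outside $\Omega$. So Lemma 3.4(a) and (b) apply to it. The last term also has $L^2$ norm $O(\delta)$. An integration by parts gives
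$$\|(\Delta y)\mathbf n\|_*\lesssim\|\partial y\|_2+\|\partial y\|_3\|D\mathbf n\|_2\lesssim\sqrt k\,\delta .\qquad∎$$

### 4.2. The nonlinear equation

The next statement follows at once from Lemma 3.4(c) and the contraction principle.

**Lemma 4.2.** *There is a universal $\varepsilon_1>0$ with the following property. Let $K:Y\to Y$ be linear with norm at most $\frac12$, and let $\|g\|_Y\le\varepsilon_1$. Then the Picard iterates for*
$$f=-g-Kf-Q(\mathcal D^*L^{-1}f,\mathcal D^*L^{-1}f),\tag{4.1}$$
*started at $0$, converge at a universal geometric rate to a solution with $\|f\|_Y\le4\|g\|_Y$.*

*Proof of Theorem 1.1(i), (ii) and Theorem 1.2(i).* Assume (3.4) and $\delta^2\le\varepsilon/k$. We seek
$$\psi=\psi_0+\psi_1,\qquad \psi_1=\mathcal D^*\omega,\qquad \omega=L^{-1}f .$$
Note that $Q(\psi_0,\psi_0)=0$. By (3.5), the equation $\mathfrak b+\mathcal D\psi+Q(\psi,\psi)=0$ is then (4.1) with
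$$g=f_0,\qquad Kf=\mathfrak b\cdot\omega+2Q(\psi_0,\psi_1).$$
We estimate $Kf$ in three pieces.

- By Lemma 3.4(a), $\|1_\Omega\,\mathfrak b\cdot\omega\|_Y\lesssim\sqrt k\,\delta\|\omega\|_\infty$.
- By invariance of the inner product and the first estimate in (3.1), $\|1_{\Omega^c}\,\mathfrak b\cdot\omega\|_{\rm I}\lesssim\delta(\|\omega\|_\infty+\|\nabla\omega\|_2)$.
- The components of $Q(\psi_0,\psi_1)$ are sums of commutators with $\mathbf n$. So Lemma 3.4(b) gives $\|Q(\psi_0,\psi_1)\|_{\rm I}\lesssim\delta\|\psi_1\|_2$.

By Lemma 3.3, each piece is $O(\sqrt k\,\delta\|f\|_Y)$. For small $\varepsilon$, Lemma 4.2 gives a solution with $\|f\|_Y\lesssim\sqrt k\,\delta$. By (1.3) and Lemma 3.1, $c+\psi$ is a monopole with the same charge as $c$. Since $\psi_0$ vanishes on the core, (3.8) gives
$$\|\psi\|_c\lesssim\delta+\|f\|_{\rm I}\lesssim k\delta .$$

The same estimates solve the linear equation $f+\mathfrak b\cdot L^{-1}f=-f_0$. This yields $\tilde\psi\in H_c$ with $\mathcal D\tilde\psi=-\mathfrak b$ and $\|\tilde\psi\|_c\lesssim k\delta$. By (3.2), $dE_c(\tilde\psi)=-2\delta^2$, which proves (1.5). At a solution of (1.1), $dE_c$ vanishes on $H_c$ by density. So (1.5) implies Theorem 1.2(i).

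For Theorem 1.1(ii), suppose first that $\delta^2\le\varepsilon/k$. By Lemma 3.4(c),
$$\|F(c+\psi)-F(c)\|_2\lesssim\|\nabla\psi\|_2+\|\psi_0\|_\infty\|\psi_1\|_2+\|\psi_1\|_4^2\lesssim k\delta+k^{3/2}\delta^2\lesssim k\delta .$$
If $\delta^2>\varepsilon/k$, then any $c'\in\mathcal M_k$ satisfies
$$\|F(c)-F(c')\|_2^2\le32\pi k+2\delta^2\lesssim k^2\delta^2.\qquad∎$$

## 5. Approximating monopoles with a large core

### 5.1. Nested shells

Let $M$ be a large universal integer, and let $k$ be large in terms of $M$. Implicit constants do not depend on $M$. Let $\nu\in\{0,1\}$ be the number of antimonopoles, and put $N=k+\nu$. Write $N=n_1+\dots+n_J$ with
$$n_j=2^{j-1}M\quad(j<J),\qquad 2^{J-1}M\le n_J<3\cdot2^{J-1}M .$$
Define
$$\rho_j=2-\frac1j,\qquad R=M+\sum_j\frac{n_j}{\rho_j},\qquad R_j=\rho_jR .$$
Then $2R/k\to1$ as $k\to\infty$.

We use the following theorem of Bondarenko, Radchenko and Viazovska [BRV]. For every large $n$ there are $n$ points on $S^2$, at mutual distances at least $\kappa n^{-1/2}$, over which every spherical harmonic of degree $1\le l\le\kappa\sqrt n$ sums to zero.

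Place such a set of $n_j$ points on the sphere of radius $R_j$, for each $j$. Call the resulting points $x_1,\dots,x_N$ and give them charges $q_i=1$. If $\nu=1$, add the point $x_0=0$ with $q_0=-1$. Put
$$v(x)=1-\sum_i\frac{q_i}{|x-x_i|},$$
$$\bar v(x)=1-\sum_j\frac{n_j}{\max(|x|,R_j)}=\frac MR+\sum_jn_j\Big(\frac1{R_j}-\frac1{|x|}\Big)_+ .$$

Let $h_j=Rn_j^{-1/4}$ and $S_j=\{||x|-R_j|<2h_j\}$. For large $M$ we have $h_j\le R/(10j(j+1))$, so the layers $S_j$ are disjoint. Define $n(x)=n_j$, where $j$ is the largest index with $|x|>R_j-2h_j$. If there is no such index, put $n(x)=M$.

For $j\ge2$ we have $|x|-R_{j-1}\ge R/(2j^2)$ on $S_j$. Since $j\lesssim\log n_j$, the second formula for $\bar v$ gives
$$\frac{n(x)}{\log^2n(x)}\lesssim R\,\bar v(x)\lesssim n(x).\tag{5.1}$$

Finally, let $r_i=R\,n(x_i)^{-4/5}$. The balls $B_{3r_i}(x_i)$ are disjoint, and for $i\ge1$ each lies in its layer. Near $x_i$ write
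$$v=m_i-\frac{q_i}{|x-x_i|}+w_i,$$
where $w_i$ is harmonic and $w_i(x_i)=0$.

**Lemma 5.1.** *With $n=n(x_i)$,*
$$n^{9/10}\le Rm_i\lesssim n,\qquad R^2|\partial w_i|\lesssim n\log n\quad\text{on }B_{3r_i}(x_i).$$
*Outside the balls $B_{r_i/2}(x_i)$,*
$$Rv\ge n(x)^{9/10},\qquad R^2|\partial v|\lesssim n(x)^{8/5}.$$

*Proof.* Let $P_j$ be the sum of $|x-x_i|^{-1}$ over the $j$-th shell. In its Legendre expansion, the terms of degree $1\le l\le\kappa\sqrt{n_j}$ cancel. So for $||x|-R_j|\ge h_j$,
$$R\,\Big|P_j(x)-\frac{n_j}{\max(|x|,R_j)}\Big|\lesssim n_j^{5/4}e^{-\kappa n_j^{1/4}}\lesssim n_j^{-1}.$$
By interior estimates for harmonic functions, the gradient of this difference is $O(R^{-2}n_j^{-3/4})$ outside $S_j$. Both bounds are summable in $j$.

For $x\in S_j$, let $P_j'$ be $P_j$ with the term of a nearest point omitted. That point remains nearest along the radial segment through $x$. The separation of the points gives
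$$R^2|\partial P_j'|\lesssim n_j\log n_j$$
on this segment. Integrating from the outer boundary of $S_j$, we obtain
$$R\,\Big|P_j'(x)-\frac{n_j}{\max(|x|,R_j)}\Big|\lesssim n_j^{3/4}\log n_j .$$

Outside the balls $B_{r_i/2}(x_i)$, the omitted term and $\nu/|x|$ are $O(R^{-1}n(x)^{4/5})$, with gradients $O(R^{-2}n(x)^{8/5})$. On the layers, $\nu/|x|$ is $O(R^{-1})$, with gradient $O(R^{-2})$. The claims now follow from (5.1) and $R^2|\partial\bar v|\lesssim n(x)$, once $M$ is large. ∎

### 5.2. Inserting the cores

The flux of $\partial v$ through a small sphere about $x_i$ is $4\pi q_i$. So on $\mathbb R^3\setminus\{x_i\}$ there is an *abelian configuration* associated with $v$. It has a parallel unit section $\tau$, with $\Phi=v\tau$ and $B=(\partial v)\tau$, and hence $\mathfrak b=0$.

We use two models. Let $c^+$ be the Prasad–Sommerfield monopole. For $r\ge1$ it is the abelian configuration of $1-1/r$, plus a remainder $\varpi$ with $|\varpi|+|\nabla\varpi|\lesssim e^{-r}$. Let $c^-$ be a fixed smooth extension to $\mathbb R^3$ of the abelian configuration of $1+1/r$ on $\{r\ge1\}$. It has charge $-1$, and its remainder is $\varpi=0$.

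Put $c_i(x)=m_i\,c^{\pm}(m_i(x-x_i))$, with the sign of $q_i$, and let $\varpi_i$ be its remainder. In a suitable gauge near $x_i$, the abelian configuration of $v$ differs from that of $m_i-q_i/|x-x_i|$ by
$$\gamma_i=(\alpha_i\tau,\,w_i\tau),\qquad \operatorname{curl}\alpha_i=\partial w_i .$$
With $\alpha_i$ in the radial gauge, Lemma 5.1 gives $r_i^{-1}|\gamma_i|+|\nabla\gamma_i|\lesssim R^{-2}n\log n$ on $B_{2r_i}(x_i)$.

Let $\chi$ be a smooth function equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Define
$$\hat c=c_i+\chi(|x-x_i|/r_i)\,(\gamma_i-\varpi_i)\quad\text{on }B_{3r_i}(x_i),$$
and let $\hat c$ be the abelian configuration of $v$ elsewhere. After trivializing the resulting bundle, we have a smooth $\hat c\in\mathcal C_k$.

Write $\mathfrak b(\hat c)=\mathfrak b^0+\mathfrak b'$. Here $\mathfrak b^0$ is the part supported in $B_{2r_0}(0)$, and $\mathfrak b^0=0$ if $\nu=0$.

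**Lemma 5.2.** *We have*
$$\|\mathfrak b^0\|_2^2\lesssim M/k,\qquad \|\mathfrak b'\|_2^2\lesssim k^{-1/3},\qquad \|\mathfrak b'\|_\sharp+k^{-1}\|\mathfrak b'\|_1\lesssim M^{-1/3}.\tag{5.2}$$
*Outside the balls $B_{r_i/2}(x_i)$,*
$$R|\Phi|\gtrsim n(x)^{9/10},\qquad R^2|F|\lesssim n(x)^{8/5}.\tag{5.3}$$

*Proof.* Since $m_ir_i\ge n^{1/10}$, we have $R|\varpi_i|+R^2|\nabla\varpi_i|\lesssim n^{-1}$ for $|x-x_i|\ge r_i/2$. Together with Lemma 5.1, this gives (5.3).

It also gives $|\mathfrak b|\lesssim R^{-2}n\log n$ on the annuli $r_i\le|x-x_i|\le2r_i$. Elsewhere $\mathfrak b$ vanishes, except for the error of $c_0$ itself, whose squared norm is $O(m_0)$. The bound on $\mathfrak b^0$ follows.

Consider a shell of $n$ points, with $r=Rn^{-4/5}$. Its contribution to $\|\mathfrak b'\|_2^2$ is
$$\lesssim nr^3R^{-4}n^2\log^2n=R^{-1}n^{3/5}\log^2n .$$
By the separation of the points, its contribution to $\|\mathfrak b'\|_\sharp$ is
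$$\lesssim R^{-2}n\log n\,\big(r^2+nr^3/R\big)\lesssim n^{-2/5}\log n .$$
We sum over the shells. Finally, $\|\mathfrak b'\|_1\lesssim R\|\mathfrak b'\|_\sharp$, because $\mathfrak b'$ is supported in $B_{3R}(0)$. ∎

### 5.3. The phases and the correction

For $1\le i\le N$, choose $\eta_i\in C_c^\infty(B_{3r_i}(x_i))$ equal to $1$ on $B_{2r_i}(x_i)$. For $\theta\in\mathbb R^N$ put
$$\hat c_\theta=\hat c+\sum_{i=1}^N\theta_i\,\big((\partial\eta_i)\tau,\,0\big)\in\mathcal A,\qquad \mathcal A=\hat c+H_{\hat c}.$$
Neither $F$ nor $\Phi$ depends on $\theta$.

Consider the gauge transformation $g_i=\exp(-2\pi\eta_i\tau)$. It equals $-1\in SU(2)$ on $B_{2r_i}(x_i)$ and $1$ outside $B_{3r_i}(x_i)$. It shifts $\theta_i$ by $2\pi$. The $g_i$ generate an affine action of $\mathbb Z^N$ on $\mathcal A$. We call a map $\mathbb R^N\to\mathcal A$ *equivariant* if it intertwines translation by $2\pi\mathbb Z^N$ with this action.

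**Proposition 5.3.** *There is a continuous equivariant family $\tilde c_\theta=\hat c_\theta+\psi_\theta\in\mathcal A$ with*
$$|\mathfrak b(\tilde c_\theta)|\lesssim|\mathfrak b^0|,\qquad \|\psi_\theta\|_{\rm ul}+k^{-1/2}\|\psi_\theta\|_2\lesssim M^{-1/3}.$$

*Proof.* By (5.2), each $\hat c_\theta$ satisfies (3.4). By (3.7) and (5.2), any $g$ with $|g|\le|\mathfrak b'|$ has $\|g\|_{\rm II}\lesssim M^{-1/3}$. So Lemma 4.2 applies at $\hat c_\theta$, with
$$g=\mathfrak b',\qquad Kf=\mathfrak b'\cdot L^{-1}f .$$
Let $\omega=L^{-1}f$ and $\psi_\theta=\mathcal D^*\omega$. By (1.3) and (3.5),
$$\mathfrak b(\tilde c_\theta)=\mathfrak b^0+\operatorname{Im}(\mathfrak b^0\cdot\omega).$$
The stated bounds follow from Lemma 3.3.

The Picard iterates are gauge covariant, so the family is equivariant. For continuity, note that $L_\theta-L_{\theta'}$ is a first-order operator and $\mathcal D^*_\theta-\mathcal D^*_{\theta'}$ is a multiplication operator. Both have smooth coefficients with fixed compact support, which tend to zero as $\theta'\to\theta$. By (3.8) and induction, each iterate $f$ is continuous in $\theta$ for the norm $\|\cdot\|_{\rm I}$, and $\mathcal D^*L^{-1}f$ is continuous in $H_{\hat c}\cap L^2$. The iterates converge uniformly in $\theta$, so $\psi_\theta$ is continuous. ∎

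*Proof of Theorem 1.1(iii).* Take $\nu=0$ and $\theta=0$. Then Proposition 5.3 gives a monopole $c_*=\hat c+\psi_*$, where $\psi_*=(a_*,\phi_*)$.

Let $U=\{1.2k<|x|<1.4k\}$. On the unit neighborhood of $U$, the configuration $\hat c$ is abelian and $0<v\le0.3$. The modulus of the Higgs field of a monopole is subharmonic. So the mean value inequality gives $|\Phi_*|\le0.3+O(M^{-1/3})\le0.4$ on $U$.

Let $\zeta=\zeta_1(\cdot/k)\in C_c^\infty(U)$, where $\zeta_1\ne0$ is fixed and $0\le\zeta_1\le1$. For $0<t\le1/k$, put $c=c_*+(0,t\zeta\tau)$. Then $U$ lies in the core of $c$, and
$$\mathfrak b(c)=-t\big((\partial\zeta)\tau+\zeta[a_*,\tau]\big).$$
The two terms are orthogonal, and $\|a_*\|_2\lesssim\sqrt k$. Hence $\delta(c)\asymp t\sqrt k$.

Let $\xi=\sum(\partial_j\zeta)\,\mathbf e_j\tau$. With derivatives taken at $c$,
$$-\langle\mathfrak b(c),\xi\rangle\asymp tk,\qquad \|\xi\|_\infty\lesssim k^{-1},\qquad \|\nabla\xi\|_2\lesssim k^{-1/2}+k^{-1}\|\psi_*\|_2\lesssim k^{-1/2}.$$
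Suppose that $c+\psi$ is a monopole, and let $d=\|\psi\|_{L^2(U)}\le\|\psi\|_c$. Pairing (1.3) with $\xi$ gives
$$tk\lesssim|\langle\psi,\mathcal D^*\xi\rangle|+|\langle Q(\psi,\psi),\xi\rangle|\lesssim k^{-1/2}d+k^{-1}d^2 .$$
Thus $d\gtrsim\min(tk^{3/2},t^{1/2}k)=tk^{3/2}\asymp k\,\delta(c)$. ∎

## 6. The Dirac index and the energy gap

In this section $\nu=1$, so $N=k+1$.

### 6.1. Absence of a cokernel near the monopoles

Identify $\mathfrak g$ with $\operatorname{Im}\mathbb H$, and let $X\in\mathfrak g$ act on $s\in\mathbb H$ by $s\mapsto-\frac12sX$. This is the fundamental representation, and $-1\in SU(2)$ acts as $-1$. Let $\mathcal P_c,\mathcal P_c^*$ be given by the formulas for $\mathcal D,\mathcal D^*$, now acting on $\mathbb H$-valued functions. They are real operators, and their complexifications are the usual Dirac operators. The identities (3.5) hold in this representation, and $|\nabla_4s|=\frac u2|s|$.

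We use the index theorem of Callias [Ca, An]. Suppose that $c\in\mathcal C$ is smooth, with $u\to1$ and $|F|\to0$ at infinity. Then $\mathcal P_c$ is Fredholm from $\{s\in L^2:\nabla s\in L^2\}$ to $L^2$, and its index is the charge of $c$.

Let $W$ be this domain for $\hat c$. By (3.5), the operators $\mathcal P_{\hat c}$ and $\mathcal P^*_{\hat c}$ with domain $W$ are adjoint to each other. Multiplication by $\psi\in L^6$ is compact from $W$ to $L^2$, with norm $O(\|\psi\|_6)$. So $\mathcal P_c:W\to L^2$ is a norm-continuous Fredholm family of index $k$ on $\mathcal A$. By the Kato–Rellich theorem, its cokernel is the kernel of $\mathcal P_c^*$ in $W$.

**Lemma 6.1.** *There is a universal $\varepsilon_2>0$ such that $\mathcal P_c$ is surjective whenever $c\in\mathcal A$ and $\delta(c)^2\le\varepsilon_2/k$.*

*Proof.* Treating $\Omega$ and its complement as in Lemma 3.1, we find $\|s\|_4^2\lesssim\sqrt k\,\|\nabla s\|_2^2$. By (3.5),
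$$\|\mathcal P_c^*s\|_2^2\ge\big(1-O(\sqrt k\,\delta)\big)\|\nabla s\|_2^2 .\qquad∎$$

### 6.2. The index bundle of the torus

**Proposition 6.2.** *Every continuous equivariant map $\mathbb R^N\to\mathcal A$ takes a value with $\delta^2\ge\varepsilon_2/k$.*

*Proof.* Such a map defines a Fredholm family between the Hilbert bundles $(\mathbb R^N\times W)/\mathbb Z^N$ and $(\mathbb R^N\times L^2)/\mathbb Z^N$ over the torus $\mathbb T^N$. It therefore has an index in $KO(\mathbb T^N)$. Equivariant maps form a convex set, so they all have the same index. We compute it for $\hat c_\theta$.

Choose a smooth partition $\chi_\infty^2+\sum_{i=0}^N\chi_i^2=1$. Here $\chi_i$ is supported in $B_{r_i}(x_i)$ and equals $1$ on $B_{r_i/2}(x_i)$, and all gradients are $O(1/r_i)$ on $B_{r_i}(x_i)$. On this ball $\hat c_\theta=c_i$. Define
$$V_+=\bigoplus_{i=0}^N\chi_i\ker\mathcal P_{c_i},\qquad V_-=\bigoplus_{i=0}^N\chi_i\ker\mathcal P^*_{c_i}.$$

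By (3.5) and Kato's inequality, the zero modes of $c^\pm$ decay exponentially. Since $m_ir_i\ge n(x_i)^{1/10}$, for large $M$ we get
$$\|\mathcal P_{\hat c_\theta}s\|_2\le R^{-1}\|s\|_2\qquad(s\in V_+).\tag{6.1}$$

Now let $s\in W$ be orthogonal to $V_+$. Then $\chi_is$ is orthogonal to $\ker\mathcal P_{c_i}$. By the Fredholm property of the models and scaling,
$$\|\mathcal P(\chi_is)\|_2\gtrsim m_i\|\chi_is\|_2 .$$
By (3.5) and (5.3),
$$\|\mathcal P(\chi_\infty s)\|_2^2\ge\int\Big(\frac{u^2}4-O(|F|)\Big)|\chi_\infty s|^2\gtrsim R^{-2}\int n(x)^{9/5}|\chi_\infty s|^2 .$$
We combine these bounds with the localization formula
$$\|\mathcal Ps\|_2^2=\sum_\chi\|\mathcal P(\chi s)\|_2^2-\sum_\chi\big\||\partial\chi|\,s\big\|_2^2 .$$
The last sum is $O\big(R^{-2}\int n(x)^{8/5}|s|^2\big)$, and $n(x)\ge M$. So for large $M$,
$$\|\mathcal P_{\hat c_\theta}s\|_2\ge2R^{-1}\|s\|_2\qquad(s\perp V_+).\tag{6.2}$$

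By (6.1), (6.2) and the min–max principle, $\mathcal P^*\mathcal P$ has no spectrum in $(R^{-2},4R^{-2})$. Its spectral subspace for $[0,R^{-2}]$ projects isomorphically onto $V_+$. The same argument applies to $\mathcal P\mathcal P^*$ and $V_-$. These projections commute with the $g_i$. Hence the index is the difference of the bundles $(\mathbb R^N\times V_\pm)/\mathbb Z^N$.

For $i\ge1$ we have $\ker\mathcal P_{c_i}^*=0$ by (3.5), so $\ker\mathcal P_{c_i}$ is a real line. The transformation $g_i$ acts by $-1$ on the $i$-th summand of $V_+$. It acts trivially on all other summands of $V_\pm$. The model $c_0$ has index $-1$. So the index of the family is
$$\ell_1+\dots+\ell_N-\underline{\mathbb R},$$
where $\ell_i$ is the Möbius bundle of the $i$-th circle. Its Stiefel–Whitney class in degree $N$ is
$$w_1(\ell_1)\cdots w_1(\ell_N)\ne0\quad\text{in }H^N(\mathbb T^N;\mathbb Z/2).$$

Suppose that an equivariant map had $\delta^2<\varepsilon_2/k$ everywhere. By Lemma 6.1, its index would be a vector bundle of rank $k=N-1$. The class in degree $N$ would then vanish, a contradiction. ∎

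### 6.3. Extracting a solution

Let $\gamma(c)$ be the norm of $dE_c$ dual to $\|\nabla\psi\|_2$.

**Lemma 6.3.** *Let $k\ge1$. Suppose that $c_l\in\mathcal C_k$ satisfy $\gamma(c_l)\to0$ and $0<\delta_-\le\delta(c_l)\le\delta_+\le1$. Then there is a solution $c\in\mathcal C$ of (1.1) with*
$$0<\delta(c)\le\delta_+,\qquad E(c)\le8\pi k+\delta_+^2 .$$

*Proof.* We omit the index $l$ where possible. Let $\sigma=(L+1)^{-1}\mathfrak b$. Then $\sigma$, $\nabla\sigma$ and $L\sigma$ are bounded in $L^2$, so $\|L\sigma\|_{\rm I}\lesssim1$. By (3.8), $\|\nabla\mathcal D^*\sigma\|_2\lesssim1$. Using (3.2) and (3.5), we get
$$\|L\sigma\|_2^2+\|\nabla\sigma\|_2^2=\langle\mathfrak b,L\sigma\rangle=\langle\mathfrak b,\mathcal D\mathcal D^*\sigma\rangle-\langle\mathfrak b,\mathfrak b\cdot\sigma\rangle\lesssim\gamma+\|\sigma\|_\infty .$$
With $\psi_0$ and $f_0$ from Lemma 4.1, we have $\|f_0\|_{\rm I}\lesssim k$. Therefore
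$$\delta^2=\langle L\sigma+\sigma,f_0\rangle-\langle\mathfrak b,\mathcal D\psi_0\rangle\lesssim k\big(\|L\sigma\|_2+\|\nabla\sigma\|_2\big)+\gamma .$$
These two estimates show that $\liminf\|\sigma_l\|_\infty>0$.

For $\mu\ge1$, Kato's inequality gives $(\mu^2-\Delta)|\sigma|\le|\mathfrak b|+\mu^2|\sigma|$. Hence
$$\|\sigma\|_\infty\le O(\mu^{-1/2})+C_\mu\|\sigma\|_{\rm ul}.$$
Taking $\mu$ large, we see that $\liminf\|\sigma_l\|_{\rm ul}>0$. After translations, we may assume that $\|\sigma_l\|_{L^2(B_1(0))}$ is bounded below.

We now use Uhlenbeck's theorem [Uh, We]. Connections on $\mathbb R^3$ with curvature bounded in $L^2$ converge weakly in $H^1_{\rm loc}$, after passing to a subsequence and applying gauge transformations. In these gauges, $\Phi_l$ and $\sigma_l$ are also bounded in $H^1_{\rm loc}$. So we may assume that $(c_l,\sigma_l)\to(c,\sigma)$ weakly in $H^1_{\rm loc}$ and strongly in $L^4_{\rm loc}$.

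By lower semicontinuity, $c\in\mathcal C$ satisfies the stated upper bounds, and $\sigma,\nabla\sigma\in L^2$. Passing to the limit in (3.2) with $\psi\in C_c^\infty$ shows that $c$ solves (1.1). Finally, $(L+1)\sigma=\mathfrak b(c)$ and $\sigma\ne0$. Hence $\mathfrak b(c)\neq0$. ∎

*Completion of the proof of Theorem 1.2.* Fix $M$ so large that all the preceding estimates hold. By (5.2) and Proposition 5.3, there is a universal $C_1$ such that
$$\delta(\tilde c_\theta)^2\le C_1/k\le1$$
for all $\theta$ and all large $k$.

Give $\mathcal A$ the Riemannian metric $\|\nabla\psi\|_2^2$, with $\nabla$ taken at the base point. By Lemma 3.1, the gradient of $E$ is a smooth vector field, and it is invariant under the $g_i$. Let $c(t)$ be the negative gradient flow starting at some $\tilde c_\theta$.

Along the flow $\delta$ decreases, and the speed is at most $4\delta$ by (3.2). For fixed $\psi\in H_{\hat c}$, estimate (3.1) gives
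$$\Big|\frac d{dt}\|\nabla^{c(t)}\psi\|_2\Big|\lesssim\sqrt k\,\|\nabla^{c(t)}\psi\|_2 .$$
So the norms stay equivalent on bounded time intervals, and the flow exists for all $t\ge0$.

At each time we thus have a continuous equivariant family $\tilde c_\theta(t)$. By Proposition 6.2, the compact sets
$$\{\theta\in\mathbb T^N:\ \delta(\tilde c_\theta(t))^2\ge\varepsilon_2/k\}$$
are nonempty. They decrease with $t$, so they have a common point $\theta$. Along that trajectory $\int_0^\infty\gamma^2\,dt<\infty$. Hence Lemma 6.3 applies to a sequence of points on it.

We obtain a solution $c$ with
$$0<\delta(c)^2\le C_1/k,\qquad E(c)\le8\pi k+1 .$$
By (1.2), its charge $k'$ satisfies $0\le k'\le k$. The proof of (1.5) used only (3.4) and the smallness of $\delta$, so we may apply it to $c$ with $\max(k',1)$ in place of $k$. Since $dE_c=0$ and $\delta(c)>0$, this forces
$$\frac{\varepsilon}{\max(k',1)}<\delta(c)^2\le\frac{C_1}k .$$
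For large $k$ we conclude that $k'\ge\varepsilon k/C_1$. ∎
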